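\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\di}{\mathrm{d}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Non-uniqueness in law for uniformly elliptic SDEs\\ in the plane and with singularities on a line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A driftless It\^o equation with a bounded, measurable, uniformly elliptic diffusion matrix is known to be unique in law in dimension one, and in dimension two if the matrix does not depend on time. Nadirashvili gave a counterexample in dimensions $d\geq3$. We settle the remaining case: uniqueness fails for a time-dependent matrix in the plane, even for one that is smooth away from the spatial origin. For $d\geq3$ we also construct time-independent counterexamples that are smooth outside a subset of a straight line of arbitrarily small Hausdorff dimension. They belong to $W^{1,p}_{\mathrm{loc}}$ for any prescribed $p<d$, which is optimal. The proof uses zero-noise limits of degenerate equations to build an error-correcting logical gate, and repeats this gate on all scales.
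\end{abstract}

\section{Introduction}

In \cite{SV79}, diffusions are characterized as solutions of a martingale problem or, equivalently, as weak solutions of the equation
\begin{equation}
\label{e:ito}
X_t=x+\int_0^t\sqrt{A(s,X_s)}\,\di B_s
\end{equation}
with a Brownian motion $B$ in $\bR^d$. Let the symmetric matrix $A$ be bounded and uniformly elliptic. If it is continuous, the law of $X$ is unique. If it is only measurable, a weak solution still exists, see \cite{Kry80}. Its law is unique for $d=1$. It is also unique for $d=2$, provided that $A$ does not depend on time or has constant trace, see \cite{Kry69} and Exercises 7.3.3 and 7.3.4 in \cite{SV79}. In higher dimensions the situation is different.

\begin{thm}[\cite{Nad97}, see also \cite{Saf99}]
For $d\geq 3$ there is a bounded, measurable, uniformly elliptic matrix $A=A(x)$ for which uniqueness in law fails for \eqref{e:ito}.
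\end{thm}

Uniqueness persists if the singularities of $A=A(x)$ are few or well organized. \cite{BP87} treated matrices that are constant on finitely many polyhedra. \cite{CEF91} and \cite{Kry92} allowed arbitrary behaviour near one point, and near suitable countable sets. \cite{Saf94} allowed a closed singular set whose Hausdorff dimension is below a threshold depending on the ellipticity constant. Further structured cases can be found in \cite{Kry04}. Uniqueness also holds for matrices of vanishing mean oscillation in $x$, see \cite{Kry07}. This includes the case $\nabla A\in L^d$ for time-independent matrices, and the case $\sup_t\|\nabla_xA(t,\cdot)\|_{L^p}<\infty$ with $p>d$.

These results leave the following two questions, which to our knowledge have remained open.
\begin{enumerate}
\item Does uniqueness in law hold for $d=2$ and every measurable, bounded, uniformly elliptic $A(t,x)$?
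\item Does it hold for $d\geq3$ if $A=A(x)$ is continuous outside a straight line, or outside a hyperplane?
\end{enumerate}
Concerning the first question, \cite{Sil22} showed that solutions of planar parabolic equations may have an arbitrarily small H\"older exponent, but this does not decide uniqueness. Recent work on critical coefficients is devoted to strong solvability. For instance, \cite{BK26} construct strong solutions for a class of matrices with critical discontinuities, and \cite{HCR26} give equations with irregular drift that have a unique law but no strong solution.

Our proof involves a zero-noise limit, as does the selection procedure of \cite{PS23}. They add a small independent \emph{ambient noise} $\e W$ to the degenerate equation $\di X=|X|^\alpha\circ\di B$ and merge the two noises into a single one with variance $|X|^{2\alpha}+\e^2$. The solution then becomes a transformed Brownian motion, so that its limit as $\e\to0$ can be identified. We read our limit in the opposite direction: the behaviour selected in the limit is already displayed, up to a small error, by a \emph{uniformly elliptic} equation. Here is the instance that we need.

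\begin{exa}
\label{ex:1}
Let $R>1$ and consider the scalar equation
\[
\di X^\e_t=\bI_{[0,R]}(X^\e_t)\,\di B_t+\e\,\di W_t,\quad X^\e_0=1.
\]
Merging the noises, we find that $X^\e$ is a Brownian motion $\beta$, $\beta_0=1$, run with the inverse of the clock
\[
t\mapsto\int_0^t\frac{\di s}{\bI_{[0,R]}(\beta_s)+\e^2}.
\]
As $\e\to0$, this clock tends to $t$ before $\beta$ hits $\{0,R\}$, and to infinity afterwards. Hence the ambient noise selects the Brownian motion absorbed at $\{0,R\}$, which ends at $0$ with probability $1-1/R$. Thus a uniformly elliptic martingale can be transported to a small neighbourhood of a prescribed point with probability close to one.

In the plane, such a transport of one coordinate can be switched on or off according to the value of the other coordinate. It then becomes a conditional instruction.
\end{exa}

The aim of this paper is to answer both questions in the negative. We work with the equation
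\begin{equation}
\label{e:main}
X_t=x+\int_0^t\sigma(s,X_s)\,\di B_s+\e W_t
\end{equation}
and assemble $\sigma$ from the instructions of Example~\ref{ex:1}. Brownian scaling does not change $\e$. Therefore one fixed $\e>0$ serves on all scales at once, provided that the errors made on different scales do not accumulate. To ensure this we use the idea of \cite{vN56} that unreliable logical gates can correct each other. Recursion over scales is also the basis of the examples of Nadirashvili and Safonov, but we do not use their constructions.

Qualitatively, a small ambient noise does not restore uniqueness in any dimension $d\geq2$. This is so even if the coefficient is singular at only one point of space.

\section{Preliminaries and the main result}

All filtrations satisfy the usual conditions. We write $[X]$ for the bracket of a continuous martingale, $e_1,e_2,\dots$ for the coordinate vectors, and $\|x\|=\max_i|x_i|$. Spaces of continuous paths carry the topology of locally uniform convergence. The matrix $\sigma$ is bounded and Borel, and $a:=\sigma\sigma^\top$.

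\begin{dfn}
A weak solution of \eqref{e:main} consists of a stochastic basis and continuous adapted processes $X$, $B$, $W$ on it such that
\begin{enumerate}
\item $(B,W)$ is a standard Brownian motion with respect to the filtration;
\item equation \eqref{e:main} holds for all $t\geq0$ a.s.
\end{enumerate}
Uniqueness in law means that the law of $X$ is determined by the starting point.
\end{dfn}

By L\'evy's theorem, $\int(a+\e^2\Id)^{-1/2}\,\di X$ is a Brownian motion. Hence \eqref{e:main} is equation \eqref{e:ito} with the uniformly elliptic matrix
\[
A=a+\e^2\Id .
\]
We use two groups of classical facts, valid for $\e>0$.

First, the laws of weak solutions are exactly the laws of continuous martingales with bracket $\int_0^tA(s,X_s)\,\di s$. The conditional law of a solution after a finite stopping time is a.s.\ the law of a solution started at the current point of space-time. A stopped solution can be continued to a solution. See Chapters 4, 6 and 12 in \cite{SV79}.

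Second, weak solutions exist for every starting point, and each of them satisfies Krylov's estimate
\begin{equation}
\label{e:krylov}
\E\int_0^T|f(t,X_t)|\,\di t\leq C\|f\|_{L^{d+1}([0,T]\times\bR^d)},
\end{equation}
where $C$ depends only on $d$, $T$, $\e$ and the bound for $\sigma$. See Chapter 2 in \cite{Kry80}.

Let us explain the construction informally. Think of a coefficient supported in a box as a device that receives a particle near the origin and answers $+$ or $-$ through the sign of its second coordinate. From one device we build another, which consults two small copies of the first and answers $+$ exactly if both of them answer $-$. Suppose that the old device answers $+$ with error probability $q$. Then the new one answers $-$ with error about $q^2$, and the next one answers $+$ with error about $2q^2$. So the answers alternate forever and remain reliable. Meanwhile the coefficients converge, since they differ only in smaller and smaller boxes. The even and the odd generations give two different solutions of the limiting equation.

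We now state the results. The total variation distance is normalized to be at most $1$, and $\gamma\in(0,1)$ is arbitrary.

\begin{thm}
\label{t:par}
Let $d\geq2$. There are $\e_0>0$, a compact set $\cT\subset(0,\infty)$ of Hausdorff dimension less than $\gamma$, and a diagonal matrix $\sigma(t,x)$ with entries in $[0,1]$ such that
\begin{enumerate}
\item $a$ is infinitely differentiable outside $\cT\times\{0\}$;
\item $a(t,\cdot)\in C^\infty(\bR^d)$ for every $t$, and $\sup_t\|\nabla_xa(t,\cdot)\|_{L^d(\bR^d)}<\infty$;
\item for every $\e\in(0,\e_0]$, equation \eqref{e:main} with $x=0$ has two weak solutions whose laws are at total variation distance at least $1-\gamma$.
\end{enumerate}
\end{thm}

\begin{thm}
\label{t:ell}
Let $d\geq3$ and $p\in(1,d)$. There are $\e_0>0$, a compact subset $\cC$ of a straight line with Hausdorff dimension less than $\gamma$, a point $x\notin\cC$, and a time-independent diagonal matrix $\sigma$ with entries in $[0,1]$ such that
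\begin{enumerate}
\item $a$ is infinitely differentiable outside $\cC$ and constant outside a compact set;
\item the distributional gradient $\nabla a$ belongs to $L^p(\bR^d)$;
\item for every $\e\in(0,\e_0]$, equation \eqref{e:main} has two weak solutions started at $x$ whose laws are at total variation distance at least $1-\gamma$.
\end{enumerate}
\end{thm}

If smoothness is not required, three values of the coefficient suffice.

\begin{thm}
\label{t:three}
There are Borel maps $v\colon[0,\infty)\times\bR^2\to\{0,e_1,e_2\}$ and $u\colon\bR^3\to\{e_1,e_2,e_3\}$ such that, for all sufficiently small $\e>0$, uniqueness in law fails for each of the equations
\[
\di X_t=v(t,X_t)\,\di\beta_t+\e\,\di W_t,\qquad \di X_t=u(X_t)\,\di\beta_t+\e\,\di W_t .
\]
Here $\beta$ is a scalar Brownian motion independent of $W$.
\end{thm}

\begin{rem}
By the results quoted in the Introduction, the restrictions on $d$ are optimal in both Theorems~\ref{t:par} and~\ref{t:ell}. The exponent $d$ in Theorem~\ref{t:par} cannot be increased, and $p=d$ is impossible in Theorem~\ref{t:ell}. Theorem~\ref{t:ell} also shows that the dimension threshold of \cite{Saf94} cannot be chosen independently of the ellipticity constant. We obtain $\e_0$ by compactness and do not estimate it.
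\end{rem}

\section{Analysis of the SDE \eqref{e:main} with vanishing ambient noise}

We treat the time-dependent and the time-independent equations together. Let $m\geq2$. Points of $\bR^{m+1}$ are written as $(x,z)$ with $x\in\bR^m$, and $z$ is called the height. Let $\Delta$ be the convex hull of $e_1,\dots,e_{m+1}$. For a Borel map $w\colon\bR^{m+1}\to\Delta$ we consider the following system for $\xi=(X,Z)$:
\begin{equation}
\label{e:sys}
\begin{aligned}
\di X^i_t&=\sqrt{w_i(\xi_t)}\,\di B^i_t+\e\,\di W^i_t,\quad i=1,\dots,m,\\
\di Z_t&=\begin{cases}-\di t&\text{in case (P)},\\
\sqrt{w_{m+1}(\xi_t)}\,\di B^{m+1}_t+\e\,\di W^{m+1}_t&\text{in case (E)}.\end{cases}
\end{aligned}
\end{equation}
In the parabolic case (P), $X$ solves a time-dependent equation \eqref{e:main} with $d=m$. In the elliptic case (E), $\xi$ solves a time-independent one with $d=m+1$.

\subsection{The zero-noise limit}

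Our estimates must be uniform over all coefficients inserted into the small boxes. For this reason we record only where each coordinate is allowed to move.

\begin{dfn}
Let $S_1,\dots,S_{m+1}\subseteq\bR^{m+1}$ be closed sets and let $\eta\in[0,1]$. A continuous adapted process $\xi=(X,Z)$ with a deterministic starting point is an \emph{$\eta$-motion} for these sets if there are $\e\in[0,\eta]$ and a progressively measurable $\Delta$-valued process $\alpha$ such that
\begin{enumerate}
\item $X^i$ is a martingale with $\di[X^i]_t=(\alpha^i_t+\e^2)\,\di t$, $i\leq m$;
\item $Z_t=Z_0-t$ in case (P), and $Z$ is a martingale with $\di[Z]_t=(\alpha^{m+1}_t+\e^2)\,\di t$ in case (E);
\item a.s., $\alpha^i_t=0$ for a.e.\ $t$ with $\operatorname{dist}(\xi_t,S_i)>\eta$, $i\leq m+1$.
\end{enumerate}
\end{dfn}

\begin{lem}
\label{l:limit}
Let $G\subset\bR^{m+1}$ be compact, let $\cE$ be a Borel set of paths, and let $\delta>0$. Assume that every $0$-motion started in $G$ belongs to the interior of $\cE$ with probability greater than $1-\delta$. Then, for all sufficiently small $\eta>0$, every $\eta$-motion started in $G$ belongs to $\cE$ with probability at least $1-\delta$.
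\end{lem}
\begin{proof}
Otherwise there are $\eta_n\to0$ and $\eta_n$-motions $\xi^n$ started in $G$ with $\P(\xi^n\in\cE)<1-\delta$. Put $\Lambda^n_t=\int_0^t\alpha^n_s\,\di s$. Each martingale coordinate of $\xi^n$ is a Brownian motion run with the clock $\Lambda_t^{n,i}+\e_n^2t$, whose rate is at most $2$. Hence the pairs $(\xi^n,\Lambda^n)$ are tight and have uniformly bounded fourth moments on bounded time intervals. By Skorokhod's representation we may assume that a subsequence converges a.s.\ to some $(\xi,\Lambda)$, with $\xi_0\in G$ deterministic.

By uniform integrability, $X^i$ and $(X^i)^2-\Lambda^i$ are martingales in the filtration generated by $(\xi,\Lambda)$. The same holds for $Z$ and $Z^2-\Lambda^{m+1}$ in case (E). The processes $\Lambda^i$ are non-decreasing with sum $t$, so $\Lambda$ has a $\Delta$-valued progressive density.

If $\xi$ avoids $S_i$ on a compact time interval, then $\Lambda^{n,i}$ is constant on this interval for all large $n$, and so is $\Lambda^i$. Thus $\xi$ is a $0$-motion. By the portmanteau theorem it belongs to the interior of $\cE$ with probability at most $1-\delta$, which is a contradiction.
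\end{proof}

We shall use the following properties of $0$-motions.
\begin{itemize}
\item The coordinate $X^i$ is constant on every time interval on which $\xi\notin S_i$, because its bracket is. In case (E) the same holds for $Z$ and $S_{m+1}$.
\item A martingale confined to an interval $[b,b']$ is absorbed at its end points. Started at $y$, it reaches $b'$ with probability at most $(y-b)/(b'-b)$.
\item Conditionally on the past of $(\xi,\Lambda)$ at a finite stopping time, the future is again a $0$-motion.
\end{itemize}

\subsection{The sequence of instructions}

Fix $\delta\in(0,1/169]$. Put $N=2m+9$, choose $R>15N/\delta$, and define the heights
\[
z_k=R^{4(N-k)},\quad k=0,\dots,N .
\]
They decrease from $z_0$ to $z_N=1$. A positive martingale is unlikely to grow by a factor of $R$. Therefore, on this scale of heights, $Z$ can play the role of time in case (E) too. Let
\begin{align*}
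D&=(-2R,2R)^m\times(1,Rz_0),& K&=[-R-1,R+1]^m\times[R-1,z_0-1],\\
\Gamma&=[-1,1]^m\times\{z_0\},& F&=[-2R,2R]^m\times\{1\},
\end{align*}
and $F^\pm=F\cap\{\pm x_2\geq1\}$. The particle will start in $\Gamma$, pass through $K\subset D$, and leave $D$ through its bottom $F$. We denote by $\cE^0$ and $\cE^\pm$ the sets of paths whose first exit from $D$ takes place in $F$ and in $F^\pm$, respectively.

Choose any $r\in(0,1/(4Rz_0)]$. The $k$th instruction is represented by the \emph{plate}
\[
\Pi_k=\{(x,z)\colon x_i\in I,\ x_l\in J,\ \|x\|\leq R,\ Rz_k\leq z\leq R^3z_k\},\quad k=1,\dots,N.
\]
In this plate the coordinate $x_i$ will move, and the coordinate $x_l$ acts as a switch. We call $i$ the direction of the plate. The data $(i,I,l,J)$ are listed below.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c|c|l}
$k$&$i$&$I$&$l$&$J$&intended effect if $x_l\in J$\\ \hline
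$1$&$1$&$[-R,-r/2]\cup[r/2,R]$&$2$&$[-2,2]$&$|x_1|\leq r/2$\\
$2,\dots,m$&$k$&$[-R,-r/2]\cup[r/2,R]$&$1$&$[-2,2]$&$|x_k|\leq r/2$\\
$m+1$&$1$&$[-1,R]$&$2$&$[-2,2]$&$x_1=-1$\\
$m+2$&$2$&$[-r,r]$&$1$&$[-2,2]$&$|x_2|\geq r$\\
$m+3$&$1$&$[-4,R]$&$2$&$[0,2]$&$x_1=-4$\\
$m+4$&$2$&$[-4,R]$&$1$&$[-5,-3]$&$x_2=-4$\\ \hline
$N$&$2$&$[-R,4]$&$1$&$[-2,2]$&$x_2=4$
\end{tabular}
\end{center}
The plates $1,\dots,m+4$ form the first round. The plates $m+5,\dots,2m+8$ form the second round and repeat the data of the first one in the same order.

We place a small copy of $D$ just above the $(m+1)$st plate of each round. Let $k_1=m+1$, $k_2=2m+5$, $h_j=R^3z_{k_j}$, and
\[
\Psi_j(x,z)=(rx,\,h_j+\rho z),\quad j=1,2,\qquad
\rho=\begin{cases}r^2&\text{in case (P)},\\ r&\text{in case (E)}.\end{cases}
\]
By the choice of $r$,
\begin{equation}
\label{e:copy}
\Psi_j(\overline D)\subset[-\tfrac12,\tfrac12]^m\times[h_j+\rho,h_j+\tfrac14]\subset K.
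\end{equation}
Put $K_1=\Psi_1(K)\cup\Psi_2(K)$. Unless stated otherwise, motions refer to the sets
\begin{equation}
\label{e:S}
S_i=K_1\cup\bigcup_{\Pi_k\text{ has direction }i}\Pi_k,\quad i\leq m,\qquad
S_{m+1}=\bR^{m+1}\setminus\bigcup_{k=1}^N\operatorname{int}\Pi_k .
\end{equation}
In particular, no direction is forbidden inside $K_1$.

\begin{lem}
\label{l:plate}
Let $(i,I,l,J)$ be the data of $\Pi_k$. Let $\xi$ be a $0$-motion started at $(x,z)$ with $\|x\|\leq4$ and $x_l\notin\partial J$. Assume one of the following:
\begin{enumerate}
\item[(a)] $z=z_{k-1}$, and in addition $x_2=-4$ if $k\in\{k_1,k_2\}$;
\item[(b)] $k=k_j$, $z=h_j+\rho$ and $\|x\|\leq1/2$.
\end{enumerate}
Then the following holds with probability at least $1-15/R$. The height reaches $z_k$ before $Rz_{k-1}$. Until then $\|X\|\leq R$, and all coordinates of $X$ except $X^i$ are constant. If $x_l\notin J$ or $x_i\notin\operatorname{int}I$, then $X^i$ is constant too. Otherwise its final value is an end point, different from $\pm R$, of the component of $I$ containing $x_i$.
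\end{lem}
\begin{proof}
Let $\tau$ be the first time at which $Z\notin(z_k,Rz_{k-1})$ or $\xi\in K_1$. Before $\tau$, the only part of $S_1\cup\dots\cup S_m$ that can be visited is $\Pi_k$. Hence only $X^i$ and $Z$ can move, and $X^i$ is constant if $x_l\notin J$ or $x_i\notin I$. Otherwise $X^i_{\cdot\wedge\tau}$ is confined to a component $[b,b']$ of $I$ and is absorbed at its end points. In particular, it is constant if $x_i\in\partial I$.

We have $\tau<\infty$ a.s. In case (E) this holds because the stopped process is a bounded martingale whose brackets add up to $t\wedge\tau$. It remains to estimate four exceptional events.

\emph{1. The event $Z_\tau=Rz_{k-1}$.} It is impossible in case (P). In case (E) it has probability at most $1/R$, since $Z_{\cdot\wedge\tau}$ is a positive martingale and $z\leq z_{k-1}$.

\emph{2. The event $\xi_\tau\in K_1$.} Under (a) it is impossible: either $K_1$ has no points with height in $[z_k,Rz_{k-1}]$, or $X^2=-4$ throughout. Under (b), the only part of $K_1$ in this range of heights is $\Psi_j(K)$, where the height is at least $h_j+(R-1)\rho$. So the event is impossible in case (P).

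In case (E), note that $i=1$ and $I=[-1,R]$. After its absorption we have $|X^1|\geq1$, so by \eqref{e:copy} the set $K_1$ can only be reached before the absorption. Until the absorption or $\tau$, whichever comes first, $X$ is in the interior of the horizontal cross-section of $\Pi_k$. Since $Z$ cannot move in $\operatorname{int}\Pi_k$, we have $Z\geq h_j$ during this period. The stopped process $Z-h_j$ is thus a non-negative martingale started at $\rho$. It reaches $(R-1)\rho$ with probability at most $1/(R-1)\leq2/R$.

\emph{3. The event $|X^i_\tau|=R$.} In this case the component has length at least $R-1$, and its other end point is within distance $8$ of $x_i$. The probability is at most $8/(R-1)\leq9/R$.

\emph{4. The event that $x_l\in J$, $Z_\tau=z_k$ and $X^i_\tau\in(b,b')$.} On this event $X$ stays in the interior of the cross-section of $\Pi_k$ while $Z$ passes from $R^3z_k$ to $Rz_k$. In case (E) this is impossible, because $Z$ cannot move in $\operatorname{int}\Pi_k$. In case (P) we use that $\alpha^i=1$ in $\operatorname{int}\Pi_k$, whence $[X^i]_\tau\geq R^3-R$. Since $\E[X^i]_\tau\leq R^2$, the probability is at most $2/R$.

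The sum of these bounds is less than $15/R$.
\end{proof}

Let $\cV_j$ be the set of paths that visit $\Psi_j(\Gamma)$ before leaving $D$.

\begin{lem}
\label{l:routes}
There is $\eta\in(0,\rho)$ with the following properties.
\begin{enumerate}
\item Every $\eta$-motion started in a set from the first row of the table belongs to the set below it with probability at least $1-\delta$:
\[
\begin{array}{c|c|c|c|c|c}
\Gamma&\Psi_1(F)&\Psi_1(F^+)&\Psi_1(F^-)&\Psi_2(F^+)&\Psi_2(F^-)\\ \hline
\cV_1&\cE^-\cup\cV_2&\cE^-&\cV_2&\cE^-&\cE^+
\end{array}
\]
\item Every $\eta$-motion for the sets $S_1=\dots=S_m=K$, $S_{m+1}=\bR^{m+1}$ started in $\Gamma$ belongs to $\cE^0$ with probability at least $1-\delta$.
\item If $K_1$ and all plates except $\Pi_N$ are omitted from \eqref{e:S}, then every $\eta$-motion started in $\Gamma$ belongs to $\cE^+$ with probability at least $1-\delta$.
\end{enumerate}
\end{lem}
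\begin{proof}
We first follow a $0$-motion, applying Lemma~\ref{l:plate} at the successive hitting times of the heights $z_k$. Each route below consists of at most $N$ steps. The probability of deviating from it is therefore at most $15N/R<\delta$.

Suppose that a round begins with $\|x\|\leq1$. Its first $m$ plates lead to a position with $\|x\|\leq r/2$ at the height $z_{k_j-1}$. The sets $S_1,\dots,S_m$ have no points with height in $[h_j+\rho z_0,Rz_{k_j-1})$. Hence, with probability at least $1-1/R$, the particle then descends to $\Psi_j(\Gamma)$ without changing $x$. This gives the route from $\Gamma$ to $\cV_1$.

Now let the particle start in $\Psi_j(F)$, so that condition (b) of Lemma~\ref{l:plate} holds. The plate $k_j$ sets $x_1=-1$. After the plate $k_j+1$ we have $r\leq|x_2|\leq1/2$. If the starting point is in $\Psi_j(F^\pm)$, then $\pm x_2\geq r$ from the outset, and $x_2$ has not changed. There are two continuations.
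\begin{itemize}
\item If $x_2\geq r$, the next two plates lead to $x_1=x_2=-4$. Every later plate leaves this position unchanged, since either $x_l\notin J$ or $x_i$ is an end point of $I$. The particle leaves $D$ through $F^-$ with $x_2=-4$.
\item If $x_2\leq-r$, the next two plates have no effect, and the round ends with $\|x\|\leq1$. For $j=1$ the second round begins, and the particle reaches $\Psi_2(\Gamma)$ as above. For $j=2$ the last plate sets $x_2=4$, and the particle leaves $D$ through $F^+$.
\end{itemize}
At every step of these routes $\|x\|\leq4$ and $x_l\notin\partial J$, as required in Lemma~\ref{l:plate}.

In part 2, the coordinates of $X$ cannot leave $[-R-1,R+1]$. The exit time from $D$ is finite, and the exit takes place through the top with probability at most $1/R<\delta$.

In part 3, Lemma~\ref{l:plate} holds with the same proof, the omitted plates having no effect. The particle reaches the height $z_{N-1}$ with unchanged $x$, and the last plate sets $x_2=4$.

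In all cases the path stays in $D$ until it reaches, from above, a point in the relative interior of one of the horizontal rectangles $\Psi_j(\Gamma)$, $F^\pm$, $F$. This point is outside the closed set $S_1\cup\dots\cup S_m$. Near it, $Z$ is decreasing in case (P) and is a Brownian motion in case (E). So the path a.s.\ crosses the rectangle immediately. All sufficiently close paths then cross it too, without leaving $D$ beforehand. Thus the path lies in the interior of the required set. We conclude by applying Lemma~\ref{l:limit} finitely many times.
\end{proof}

\section{Analysis of the SDE \eqref{e:sys} with nested coefficients}

From now on, $\eta$ is the number from Lemma~\ref{l:routes}, $\e_0:=\eta$, and $\e\in(0,\e_0]$.

A \emph{module} is a Borel map $w\colon\bR^{m+1}\to\Delta$ equal to $e_{m+1}$ outside $K$. Let $w^\sharp$ be equal to $e_i$ on the plates of direction $i$ and to $e_{m+1}$ elsewhere. Let $w^\flat$ be equal to $e_2$ on $\Pi_N$ and to $e_{m+1}$ elsewhere. Let $\varphi$ be a smooth probability density supported in the ball of radius $\eta$ around the origin. We carry out the construction in two versions:
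\[
(w^*,w^0)=(w^\sharp*\varphi,\ w^\flat*\varphi)\quad\text{(smooth)},\qquad
(w^*,w^0)=(w^\sharp,\ w^\flat)\quad\text{(discrete)}.
\]
In both versions $w^*$ and $w^0$ are modules. Since $\eta<\rho$,
\begin{equation}
\label{e:free}
w^*(x,z)=e_{m+1}\quad\text{for all }x\in\bR^m,\ z\in[h_j+\rho,h_j+\tfrac14],\ j=1,2.
\end{equation}
For a module $w$ define a new module
\[
\Phi w=\begin{cases}w\circ\Psi_j^{-1}&\text{on }\Psi_j(D),\ j=1,2,\\ w^*&\text{elsewhere}.\end{cases}
\]
By \eqref{e:copy} and \eqref{e:free}, $\Phi w=w^*$ outside $K_1$. This has two consequences. In the smooth version, $\Phi$ maps smooth modules to smooth modules. In both versions, and for every module $w$, each solution of \eqref{e:sys} with the coefficient $\Phi w$ is an $\eta$-motion for the sets \eqref{e:S}.

We measure the reliability of a module by the error probabilities
\[
q^\pm(w)=\sup\P(\xi\notin\cE^\pm),
\]
where the supremum is taken over all weak solutions of \eqref{e:sys} started in $\Gamma$.

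\begin{lem}
\label{l:gate}
For every module $w$,
\begin{equation}
\label{e:gate}
q^+(\Phi w)\leq3\delta+2q^-(w),\qquad q^-(\Phi w)\leq4\delta+q^+(w)^2.
\end{equation}
\end{lem}
\begin{proof}
Let $\xi$ solve \eqref{e:sys} with the coefficient $\Phi w$, and assume first that it starts in $\Psi_j(\Gamma)$. By Brownian scaling and the choice of $\rho$, the process $\Psi_j^{-1}(\xi_{r^2t})$ solves \eqref{e:sys} with the coefficient $w$ and \emph{with the same $\e$} until it leaves $D$. After that time we can continue it as a solution. Every solution for a module is an $\eta$-motion of the kind considered in part 2 of Lemma~\ref{l:routes}. Hence the exit point $\zeta_j$ of $\xi$ from $\Psi_j(D)$ satisfies
\begin{equation}
\label{e:call}
\P\big(\zeta_j\notin\Psi_j(F^\pm)\big)\leq q^\pm(w),\qquad \P\big(\zeta_j\notin\Psi_j(F)\big)\leq\delta .
\end{equation}
Note that the second bound does not depend on $w$.

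Now let $\xi$ start in $\Gamma$. We apply \eqref{e:call} and part 1 of Lemma~\ref{l:routes} conditionally at successive stopping times.

For the first inequality, consider the passages
\[
\Gamma\to\Psi_1(\Gamma)\to\Psi_1(F^-)\to\Psi_2(\Gamma)\to\Psi_2(F^-)\to F^+
\]
within $D$. They fail with conditional probabilities at most $\delta$, $q^-(w)$, $\delta$, $q^-(w)$ and $\delta$, respectively. If all of them succeed, then $\xi\in\cE^+$.

For the second inequality, write $q=q^+(w)$. A solution started in $\Psi_2(\Gamma)$ fails to belong to $\cE^-$ with probability at most $q+\delta$, because of the passages $\Psi_2(\Gamma)\to\Psi_2(F^+)\to F^-$. A solution started in $\Psi_1(F)$ belongs to $\cE^-\cup\cV_2$ with probability at least $1-\delta$. It therefore fails to belong to $\cE^-$ with probability at most $\delta+(q+\delta)$. If it starts in $\Psi_1(F^+)$, this probability is at most $\delta$.

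Starting from $\Gamma$, the particle reaches $\Psi_1(\Gamma)$ and then leaves $\Psi_1(D)$ through $\Psi_1(F)$, except on an event of probability at most $2\delta$. The probability that it does so outside $\Psi_1(F^+)$ is at most $q$. Altogether,
\[
\P(\xi\notin\cE^-)\leq2\delta+\delta+q(q+\delta)\leq4\delta+q^2.\qedhere
\]
\end{proof}

Define $w^n=\Phi w^{n-1}$, $n\geq1$. These modules do not depend on $\e\in(0,\e_0]$.

\begin{lem}
\label{l:alternate}
For all $n\geq0$ we have $q^+(w^{2n})\leq13\delta$ and $q^-(w^{2n+1})\leq5\delta$.
\end{lem}
\begin{proof}
Part 3 of Lemma~\ref{l:routes} gives $q^+(w^0)\leq\delta$. If $q^+(w^{2n})\leq13\delta$, then \eqref{e:gate} and $\delta\leq1/169$ yield
\[
q^-(w^{2n+1})\leq4\delta+169\delta^2\leq5\delta,\qquad q^+(w^{2n+2})\leq3\delta+10\delta=13\delta.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{t:par}, \ref{t:ell} and \ref{t:three}}

We take $m=d$ in case (P) and $m=d-1$ in case (E). The parameters are chosen in the order $\delta$, $R$, $r$, $\eta$. Let $\delta=\min\{1/169,\gamma/18\}$. Let $r$ be so small that $\log2/\log(1/r)<\gamma$ and, for Theorem~\ref{t:ell}, that $2r^{d-p}<1$.

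\subsection{The limiting coefficient}

Put $K_0=K$ and $K_{n+1}=\Psi_1(K_n)\cup\Psi_2(K_n)$. By \eqref{e:copy} these compact sets decrease. Their intersection $\cC$ lies on the line $\{x=0\}$, since $\|x\|\leq r^n(R+1)$ on $K_n$. It is covered by $2^n$ segments of length $\rho^nz_0$, so its Hausdorff dimension is at most $\log2/\log(1/\rho)<\gamma$.

Any two modules agree outside $K_0$. By induction, $w^{n'}=w^n$ outside $K_n$ for all $n'\geq n$. We can therefore define a module $w$ by
\[
w=w^n\ \text{ outside }K_n,\ n\geq0,\qquad w=e_{m+1}\ \text{ on }\cC.
\]
The coefficient in \eqref{e:main} is $\sigma=\sqrt a$, where
\begin{align*}
a(t,x)&=\diag\big(w_1(x,z_0-t),\dots,w_m(x,z_0-t)\big)&&\text{in case (P)},\\
a&=\diag(w_1,\dots,w_{m+1})&&\text{in case (E)}.
\end{align*}
We define $a^n$ from $w^n$ in the same way. In case (P) we put $\cT=\{z_0-z\colon(0,z)\in\cC\}\subset[1,z_0]$.

Consider the smooth version. All $w^n$ are smooth, so $w$ is smooth outside $\cC$. This proves part 1 of Theorems~\ref{t:par} and~\ref{t:ell}.

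By \eqref{e:copy} and \eqref{e:free}, every horizontal section $w(\cdot,z)$ is either constant or of the form $x\mapsto w^*(r^{-n}x,z')$ for some $n\geq0$ and $z'\in\bR$. The $L^m(\bR^m)$-norm of the gradient is invariant under dilations. This proves part 2 of Theorem~\ref{t:par}.

In case (E) we have
\[
\|\nabla w^{n+1}\|_{L^p}^p=\|\nabla w^*\|_{L^p}^p+2r^{d-p}\|\nabla w^n\|_{L^p}^p .
\]
Thus the gradients are bounded in $L^p$. Since $w^n-w\to0$ in $L^1$ and $p>1$, part 2 of Theorem~\ref{t:ell} follows.

\subsection{Two solutions with different laws}

The remaining argument applies to both versions. Let $\xi^n$ be a solution of \eqref{e:sys} with the coefficient $w^n$, started at $(0,z_0)\in\Gamma$. This point does not belong to $\cC$. The laws of $\xi^n$ are tight. Let $\xi^+$ be a limit in law along a subsequence of even indices, and let $\xi^-$ be a limit along a subsequence of odd indices.

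We check that both limits solve \eqref{e:sys} with the coefficient $w$. Denote by $Y^n$ the vector of the $d$ martingale coordinates of $\xi^n$, and by $Y$ that of the limit. By uniform integrability, $Y$ is a martingale. Estimate \eqref{e:krylov} holds for all $Y^n$ with the same constant. It passes to $Y$, first for continuous compactly supported $f$ and then for all Borel $f$.

Fix $T,\kappa>0$ and choose a bounded continuous matrix $\widetilde a$ with $\|a-\widetilde a\|_{L^{d+1}([0,T]\times\bR^d)}\leq\kappa$. Let $s<t\leq T$, and let $H$ be a continuous functional of the path on $[0,s]$ with $|H|\leq1$. Then
\[
\E\Big[H(Y^n)\Big(Y^n_t(Y^n_t)^\top-Y^n_s(Y^n_s)^\top-\int_s^t\big(a^n(u,Y^n_u)+\e^2\Id\big)\,\di u\Big)\Big]=0.
\]
By \eqref{e:krylov}, replacing $a^n$ with $\widetilde a$ causes an error of at most $C(\kappa+\|a^n-a\|_{L^{d+1}})$. The last norm tends to zero because the Lebesgue measure of $K_n$ does. After this replacement we pass to the limit in law. We then replace $\widetilde a$ with $a$, at the cost of another $C\kappa$, and let $\kappa\to0$. This shows that $Y$ has the bracket $\int(a(u,Y_u)+\e^2\Id)\,\di u$. Hence $Y$ has the law of a weak solution of \eqref{e:main}.

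Every martingale coordinate of $\xi^\pm$ is a Brownian motion run with a clock of rate at least $\e^2$, and in case (P) the height is strictly decreasing. So $\xi^\pm$ a.s.\ reaches $\partial D$ and then immediately leaves $\overline D$. The exit point from $D$ is therefore an a.s.\ continuous functional of the path. As the sets $F^\pm$ are closed, Lemma~\ref{l:alternate} gives
\[
\P(\xi^+\in\cE^+)\geq1-13\delta,\qquad\P(\xi^-\in\cE^-)\geq1-5\delta.
\]
The sets $\cE^+$ and $\cE^-$ are disjoint. The total variation distance between the two laws is thus at least $1-18\delta\geq1-\gamma$. This completes the proof of Theorems~\ref{t:par} and~\ref{t:ell}.

Finally, take the discrete version with $m=2$. Then $w$ takes only the values $e_1,e_2,e_3$. In case (P) we have $a=vv^\top$ with $v\in\{0,e_1,e_2\}$, and in case (E) we have $a=uu^\top$ with $u=w$. The set of laws of weak solutions depends on $\sigma$ only through $a$, so Theorem~\ref{t:three} follows. \qed

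\begin{rem}
The construction can also be read analytically. In the smooth version, let $f_n$ solve the backward Kolmogorov equation (case (P)) or the Dirichlet problem (case (E)) in $D$ for the matrix $a^n+\e^2\Id$, with boundary data $\max\{-1,\min\{x_2,1\}\}$. By Lemma~\ref{l:alternate}, $f_{2n}\geq1-26\delta$ and $f_{2n+1}\leq-1+10\delta$ on $\Gamma$. Thus the solutions do not converge, although the coefficients are uniformly elliptic and eventually coincide with $a+\e^2\Id$ on every compact set disjoint from the singular set.
\end{rem}

\end{document}
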